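\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\MCN}{{\sf Minimum Crossing Number}\xspace}
\newcommand{\RS}{{\sf Crossing Number with Rotation System}\xspace}
\newcommand{\optcro}[1]{\mathsf{OPT}_{\mathsf{cr}}(#1)}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\dmax}{d_{\max}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\norm}[1]{\lVert #1\rVert}

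\begin{document}

\title{Improved Algorithms for the Graph Crossing Number Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \MCN problem asks for a drawing of an $n$-vertex graph with as few edge crossings as possible. The best known approximation ratio, due to Chuzhoy and Tan, is $2^{O((\log n)^{7/8}\log\log n)}\cdot\poly(d)$, where $d$ is the maximum degree.

We give an efficient randomized algorithm that finds a drawing with $O(\opt\cdot\poly(d\log n))$ crossings, where $\opt$ is the crossing number. This is the first polylogarithmic approximation for bounded-degree graphs. We also give a $2^{O(\sqrt{\log n\log\log n})}$-approximation for all graphs, with no dependence on the degrees. The analysis further shows that a graph with odd crossing number $k$ has crossing number $O(k\poly\log k)$. The previous bound was quadratic.
\end{abstract}

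\section{Introduction}

In a drawing of a graph $G$, the vertices are distinct points of the plane, and each edge is a curve that joins its endpoints and avoids all other vertices. Two edges have finitely many common interior points, they cross at each of them, and no third edge passes through such a point. These points are the \emph{crossings} of the drawing. The least possible number of crossings is the \emph{crossing number} $\optcro{G}$, and \MCN is the problem of finding a drawing that attains it. We write $n$ for the number of vertices and $\dmax$ for the maximum degree.

The problem is NP-hard~\cite{GJ}, and it is APX-hard already on cubic graphs~\cite{Cab}. Algorithms based on balanced cuts find drawings with $(n+\optcro G)\poly(\dmax\log n)$ crossings~\cite{LR,EGS}. Chuzhoy~\cite{Chu}, building on~\cite{CMS}, removed the additive term $n$. Her algorithm produces $(\optcro G)^{10}\poly(\dmax\log n)$ crossings, and gives an $\tilde O(n^{9/10}\poly(\dmax))$-approximation. The exponent $10$ was lowered to $2$ by the work of Kawarabayashi and Sidiropoulos~\cite{KS17,KS19}, and to $2-1/20$ by Chuzhoy, Mahabadi and Tan~\cite{CMT}. Chuzhoy and Tan~\cite{CT} then achieved the approximation ratio $2^{O((\log n)^{7/8}\log\log n)}\poly(\dmax)$, which is the best we are aware of. All these bounds are polynomial in $\dmax$. Apart from special classes, such as dense graphs~\cite{Sol24}, we know of no earlier non-trivial approximation that is free of this dependence.

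A related question is how much smaller the crossing number can become if we count only the pairs of edges that cross an odd number of times. The minimum number of such pairs is the \emph{odd crossing number}. Pach and T\'oth~\cite{PT} showed that $\optcro G\le 2k^2$ when the odd crossing number is $k$, and the two parameters can differ~\cite{PSS08}. If $k$ is instead the \emph{pair crossing number}, which counts all crossing pairs, a sequence of improvements~\cite{Mat,KT,Sol22} has led to the bound $O(k^{3/2})$.

\medskip\noindent{\bf Our results and techniques.}
We prove two approximation results for simple graphs.

\begin{theorem}\label{thm:low}
Given an $n$-vertex graph $G$ of maximum degree $\dmax$, an efficient randomized algorithm finds, with high probability, a drawing of $G$ with $O(\optcro G\cdot\poly(\dmax\log n))$ crossings.
\end{theorem}

\begin{theorem}\label{thm:all}
Given any $n$-vertex graph $G$, an efficient randomized algorithm finds, with high probability, a drawing of $G$ with at most $2^{O(\sqrt{\log n\log\log n})}\cdot\optcro G$ crossings.
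\end{theorem}

We do not obtain the common strengthening of the two theorems, a polylogarithmic ratio for all degrees. Section~\ref{sec:concl} explains what is missing.

Theorem~\ref{thm:low} is proved through the \RS problem. Its input is a multigraph, together with a cyclic order of the edges at each vertex. A feasible drawing must realize each of these orders, either clockwise or counterclockwise. We use the following reduction.

\begin{theorem}[{\cite[Theorem 1.3]{CMT}}]\label{thm:CMT}
From an $n$-vertex graph $G$ of maximum degree $\dmax$, one can efficiently compute an instance of \RS whose number of edges and optimal value are both $O(\optcro G\poly(\dmax\log n))$. Any solution of value $X$ to this instance can be efficiently turned into a drawing of $G$ with $O((X+\optcro G)\poly(\dmax\log n))$ crossings.
\end{theorem}

Theorem~\ref{thm:low} is immediate from this reduction and the next theorem.

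\begin{theorem}\label{thm:rot}
\RS has an efficient randomized $O(\log^{17}m)$-approximation algorithm on $m$-edge multigraphs of arbitrary degree.
\end{theorem}

The analysis uses only the parity of the number of crossings between each pair of edges. It therefore also gives the following bound, for graphs of any degree.

\begin{corollary}\label{cor:odd}
If the odd crossing number of $G$ is at most $k$, where $k\ge2$, then $\optcro G=O(k\log^{16}k)$. In particular, this holds if the pair crossing number is at most $k$.
\end{corollary}

The proofs have three ingredients. The first is a contraction step. Once a spanning tree is contracted, the graph has a single vertex, and the crossings that are needed are determined by parities. So it is enough to control parities during contractions. Working with parities goes back to Hanani and Tutte~\cite{Han,Tut}, and Pelsmajer, Schaefer and \v Stefankovi\v c~\cite{PSS07} combined it with edge contractions. We contract random trees in which every vertex picks its parent according to a flow, as in the rounding of confluent flows~\cite{CRS}. Two root paths of such a tree are independent until they merge, and crossings within their common part cancel modulo $2$. For this we need flows whose load has a small second moment. Such flows appear in a lemma of Sidiropoulos in~\cite{Chu}, and the alternative between such flows and a large crossing number appears in~\cite{CT}. We give a short proof of a version of this alternative.

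The second ingredient is a decomposition of logarithmic depth into sets that are well-linked both inside and outside. Splitting an instance along such sets is the \emph{basic disengagement} of Chuzhoy and Tan~\cite{CT}. They also used Gomory--Hu trees to isolate the path-like graphs in which such sets are hard to find. We show that the decomposition can be continued until all pieces are path-like in a strong sense, and that such pieces can be drawn directly, in three contraction steps. Every piece is compared with the original optimal drawing, so the losses of different levels add up instead of multiplying. The local search that builds the decomposition is in the style of~\cite{Rac,BKR}.

The third ingredient, needed only for Theorem~\ref{thm:all}, is a way to choose the cyclic orders at high-degree vertices. We build one spanning tree bottom-up, following the scheme of Alon, Karp, Peleg and West~\cite{AKPW}, with boundary-linked clusters as in~\cite{GRST}. We relax the choice of the cyclic orders to Min UnCut, whose connection with drawings of binary trees is known from~\cite{BBB}. We then round the solution with the tournament quicksort of Ailon, Charikar and Newman~\cite{ACN}, using the same random pivots everywhere.

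\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} contains definitions and basic tools, and Section~\ref{sec:overview} describes the decomposition. The contraction step is in Section~\ref{sec:contract}. Sections~\ref{sec:alg} and~\ref{sec:iter} prove Theorem~\ref{thm:rot} and Corollary~\ref{cor:odd}, and Section~\ref{sec:general} proves Theorem~\ref{thm:all}. Three proofs are deferred to the Appendix.

\section{Preliminaries and Notation}\label{sec:prelim}

\noindent{\bf General Notation.}
Graphs may have parallel edges and loops, and are connected unless we say otherwise. We use $m\ge4$ as an upper bound on the number of edges of the input. All auxiliary graphs have $m^{O(1)}$ edges. Logarithms are to base $2$. For a vertex set $X$, we denote by $E(X)$ the edges inside $X$, and by $\out(X)$ the edges with exactly one endpoint in $X$. We let $\deg(v)=|\out(v)|$, so loops are not counted, and $\vol(X)=\sum_{v\in X}\deg(v)$. We bound the expected number of crossings; repeating the algorithm and keeping the best drawing gives high probability.

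We use the following form of the approximation algorithm for Min UnCut.

\begin{theorem}[\cite{ACMM}]\label{thm:uncut}
Given $N$ equations over $\F$, each of the form $x+y=0$ or $x+y=1$, an efficient randomized algorithm finds an assignment that violates at most $O(\sqrt{\log N})$ times the minimum possible number of them.
\end{theorem}

\subsection{Rotation Systems and Parities}

Every edge consists of two half-edges. A \emph{rotation system} $\rho$ specifies a cyclic order of the half-edges at each vertex, and a drawing \emph{respects} $\rho$ if these are its clockwise orders. To \emph{flip} a vertex is to reverse its order. Contracting a non-loop edge with half-edges $h,h'$ merges the orders $(A,h)$ and $(h',B)$ into $(A,B)$. We write $\rho/F$ for the result of contracting a forest $F$.

We identify edge sets with vectors in $\F^E$, and put $x_h=x_e$ when $h$ is a half-edge of $e$. A set is \emph{even at $v$} if it has an even number of half-edges at $v$, and \emph{even} if this holds at every vertex. List the half-edges at $v$ in their cyclic order, starting anywhere. For $x,y$ that are even at all vertices of a set $X$, define, modulo $2$,
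\[
\omega_v(x,y)=\sum_{h<h'\text{ at }v}x_hy_{h'}\quad(v\in X),\qquad
\omega_X(x,y)=\sum_{v\in X}\omega_v(x,y)+\sum_{e\in E(X)}x_ey_e .
\]
We write $\omega$ for $\omega_{V(G)}$. This is the classical intersection form of $\rho$; see~\cite{SS} for a similar formula. If $x$ and $y$ have two half-edges each at $v$, all four distinct, then $\omega_v(x,y)=1$ iff the two pairs alternate.

\begin{observation}\label{obs:form}
\begin{enumerate}
\item[(a)] The value $\omega_v(x,y)$ does not depend on the starting half-edge. Flipping $v$, or exchanging $x$ and $y$, adds $\sum_{h\text{ at }v}x_hy_h$ to it. Hence flipping all vertices of $S\subseteq X$ adds $\sum_{e\in\out(S)}x_ey_e$ to $\omega_X(x,y)$.
\item[(b)] Contracting a non-loop edge of $E(X)$ does not change $\omega_X(x,y)$.
\end{enumerate}
\end{observation}
\begin{proof}
Moving the first half-edge to the end adds $x_1\sum_{h>1}y_h+y_1\sum_{h>1}x_h=2x_1y_1=0$. The sums of $x_hy_{h'}$ over $h<h'$, over $h>h'$ and over $h=h'$ add up to $0$, which gives the rest of (a). For (b), let $e$ be the contracted edge, and let $(A,h)$ and $(h',B)$ be the two orders. On each of $A$ and $B$, the entries of $x$ sum to $x_e$ and those of $y$ sum to $y_e$. Before the contraction, each of $h$, $h'$ and $e$ contributes $x_ey_e$. After it, the pairs in $A\times B$ contribute $x_ey_e$. All other terms are unchanged.
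\end{proof}

\begin{definition}
A bilinear form $\beta$ on $\F^E$ \emph{represents} $\rho$ if $\beta(x,y)=\omega(x,y)$ for all even $x,y$. Its \emph{support} $\supp\beta$ consists of the unordered pairs $\{a,b\}$ of distinct edges with $\beta(a,b)=1$ or $\beta(b,a)=1$. The form is \emph{alternating} if it is symmetric with zero diagonal. We denote by $\norm\rho$ the least size of the support of an alternating form representing $\rho$. A set $z$ of pairs of distinct edges is \emph{admissible} if it contains the support of an alternating form that represents some rotation system of the graph.
\end{definition}

\begin{lemma}\label{lem:drawing}
In a drawing that respects $\rho$, let $\beta(a,b)$ be the parity of the number of crossings of distinct edges $a,b$, and let $\beta(a,a)=0$. Then $\beta$ represents $\rho$. In particular, at least $\norm\rho$ pairs of edges cross an odd number of times.
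\end{lemma}
\begin{proof}
Replace the vertices by small discs. Draw a copy of each edge alongside it, leaving both discs just after the original in clockwise order. The copy has to change sides, so it crosses the original an odd number of times. Take the originals of the edges of $x$ and the copies of the edges of $y$, and close each family into curves by pairing its ends inside the discs. Modulo $2$, the two families cross $\beta(x,y)+\sum_ex_ey_e$ times outside the discs, and $\omega_v(x,y)+\sum_hx_hy_h$ times in the disc of $v$. The last terms cancel when summed over $v$. Closed curves in the plane cross an even number of times, so $\beta(x,y)=\omega(x,y)$.
\end{proof}

Let $T$ be a spanning tree, and let $\gamma_e$ be the fundamental cycle of an edge $e\notin T$. Two edges $e,f\notin T$ \emph{interlace} if their half-edges alternate in $\rho/T$. By Observation~\ref{obs:form}, this happens iff $\omega(\gamma_e,\gamma_f)=1$. Let $I(T,\rho)$ be the number of interlacing pairs. We can draw $T$ in a disc without crossings, and draw the other edges as chords of the complementary disc of the sphere. This \emph{tree drawing} respects $\rho$ and has exactly $I(T,\rho)$ crossings.

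Our only other lower bound comes from $K_5$.

\begin{lemma}\label{lem:K5}
Let $z$ be admissible. For $1\le i<j\le5$, let $P_{ij}$ be a path between vertices $v_i$ and $v_j$. Suppose that in each of the $15$ pairs $P_{ij},P_{kl}$ with four distinct indices, the two paths are vertex-disjoint. Then one of these pairs has edges $a\in P_{ij}$ and $b\in P_{kl}$ with $\{a,b\}\in z$.
\end{lemma}
\begin{proof}
Let $\beta$ be an alternating form with support in $z$ that represents some $\rho$, and let $\beta_0$ come from a drawing that respects $\rho$. A small perturbation of the ten paths is a drawing of $K_5$. Every drawing of $K_5$ has an odd number of crossings between independent edges~\cite{Han,Tut}, so the sum of $\beta_0(P_{ij},P_{kl})$ over the $15$ pairs is $1$.

It suffices to show that the same sum is $0$ for $\theta=\beta+\beta_0$, a symmetric form that vanishes on pairs of even sets. Put $Q_i=P_{i5}$ and $Q_5=0$. Then $P_{ij}=Q_i+Q_j+Z_{ij}$ with $Z_{ij}$ even. Expand the sum. The terms $\theta(Z_{ij},Z_{kl})$ vanish, each term $\theta(Z_{ij},Q_k)$ that occurs does so twice, and each term $\theta(Q_i,Q_k)$ that occurs does so six times.
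\end{proof}

\subsection{Well-linkedness}

\begin{definition}
A non-negative function $d$ on a vertex set $X$ is \emph{$c$-routable} if there is a random vertex of $X$, called the \emph{center}, together with a flow in $G[X]$ in which every $v$ sends $d(v)$ units to the center, such that each edge has expected load at most $c$. The set $X$ is \emph{$c$-linked} if $v\mapsto|\out(v)\cap\out(X)|$ is $c$-routable, and \emph{$c$-tight} if $v\mapsto\deg(v)$ is $c$-routable.
\end{definition}

One flow per center suffices, so an optimal distribution can be found by linear programming. Decreasing $d$ preserves routability. Linked sets and tight sets induce connected subgraphs. For a linked set, we think of each edge of $\out(X)$ as carrying one unit into $X$.

\begin{observation}\label{obs:lift}
Let $X$ be $c$-linked. Consider a random flow to a random center in the graph with $X$ contracted, with no source at the contracted vertex, and with expected load at most $\lambda$ on each edge of $\out(X)$. It extends to such a flow in $G$, with expected load at most $\lambda c$ on each edge of $E(X)$.
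\end{observation}
\begin{proof}
Independently choose a center of $X$ and its flow. Connect each edge of $\out(X)$ to this center by its own unit of that flow, scaled and directed as needed.
\end{proof}

\begin{theorem}[Leighton--Rao~\cite{LR}]\label{thm:LR}
Given an $n$-vertex graph, not necessarily connected, vertex weights $d$ of total weight $k>0$, and $\epsilon>0$, one can efficiently either find a cut $(A,B)$ with $|E(A,B)|<\epsilon\min\{d(A),d(B)\}$, or route $d(u)d(v)/k$ units between all ordered pairs $u,v$ with congestion $O(\epsilon^{-1}\log n)$.
\end{theorem}

In the second case $d$ is $O(\epsilon^{-1}\log n)$-routable, with a center chosen in proportion to $d$.

\subsection{Well-linked Decompositions}

We use two parameters, $c_1=\Theta(\log^2m)$ and $c_2=20c_1^2$. The next theorem is the standard well-linked decomposition, with an additional guarantee for the complements. It is proved in Appendix~\ref{app:wl}.

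\begin{theorem}\label{thm:wl}
Any set $S\subsetneq V(G)$ can be efficiently partitioned into $c_1$-linked sets $C$ with $\sum_C|\out(C)|\le2|\out(S)|$. Moreover, if $V(G)\setminus S$ is $c$-linked for some $c\ge5$, then so is every $V(G)\setminus C$.
\end{theorem}

\begin{corollary}\label{cor:wl}
Let $|V(G)|\ge2$, and let $\mu\le m^{O(1)}$ be a positive integer. Any $S\subseteq V(G)$ can be efficiently partitioned into sets $X$ with $\sum_X|\out(X)|\le2|\out(S)|+2\vol(S)/\mu$, such that $v\mapsto|\out(v)\cap\out(X)|+\deg(v)/\mu$ is $c_1$-routable on each $X$.
\end{corollary}
\begin{proof}
Replace every edge by $\mu$ parallel copies, join every $v\in S$ to one new vertex by $\deg(v)$ edges, and apply Theorem~\ref{thm:wl} to $S$.
\end{proof}

\section{High Level Algorithm Overview}\label{sec:overview}

Let $G=(V,E)$ be loopless, with $|V|\ge2$. A set $C\subsetneq V$ with $|C|\ge2$ is a \emph{cell} if $C$ is $c_1$-linked and $V\setminus C$ is $c_2$-linked. Suppose a set $W\subsetneq V$ is partitioned into cells and single vertices, called its \emph{children}. The \emph{torso} $H_W$ is obtained from $G$ by contracting each child, contracting $V\setminus W$ into a \emph{root} vertex, and deleting the loops. We want all torsos to have the following form.

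\begin{definition}
A loopless graph is a \emph{chain} if it has disjoint non-empty $O(c_1)$-tight sets $A_0,\ldots,A_r$, with $r\ge0$, and vertex sets $L_0,\ldots,L_{r-1}$, such that:
\begin{enumerate}
\item[(C1)] $L_t$ contains $A_0,\ldots,A_t$ and is disjoint from $A_{t+1},\ldots,A_r$;
\item[(C2)] $|E(A_t,A_{t+1})|\ge|\out(L_t)|/160$ for $0\le t<r$;
\item[(C3)] every set $Y$ disjoint from $A_0\cup\cdots\cup A_r$ has $\vol(Y)\le500|\out(Y)|$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:partition}
Let $W\subsetneq V$ be non-empty, with $V\setminus W$ being $c_2$-linked. We can efficiently partition $W$ into single vertices and cells of size at most $|W|/2$, so that $H_W$ is a chain. We also find the sets $A_t$ and $L_t$.
\end{theorem}

We prove this theorem in Section~\ref{sec:iter}. The algorithm applies it to $W_0=V\setminus\{v_0\}$, for an arbitrary vertex $v_0$, and then recursively to every cell that appears. Let $\mathcal W$ consist of $W_0$ and all these cells. Every vertex lies in $O(\log m)$ sets of $\mathcal W$.

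Next, we choose a random spanning tree in each cell $C$. Given a rotation system of $G$, this tree defines a cyclic order on $\out(C)$, so every torso receives a rotation system. We also choose a random spanning tree of each torso, take its tree drawing, and glue these drawings together. None of the trees depends on the rotation system. The flips can therefore be chosen at the very end, by a single application of Theorem~\ref{thm:uncut}.

\section{Graph Contraction Step}\label{sec:contract}

The input to this step is a graph $G$, a family $\mathcal X$ of disjoint vertex sets that induce connected subgraphs, and edge weights $w:E\to[0,1]$. We require that $d(v)=\sum_{e\in\out(v)}w(e)$ is $c$-routable on every $X\in\mathcal X$, for some $c\ge1$. Let $\bar w(a)=1$ if $a$ is a non-loop edge inside some $X\in\mathcal X$, and $\bar w(a)=w(a)$ otherwise.

The output is a forest $F$, consisting of a rooted spanning tree of each $G[X]$. Let $P_v$ be the path from $v$ to its root, which is empty if $v$ lies in no $X$. The \emph{lift} of an edge $e=uv\notin F$ is $\hat e=e+P_u+P_v$. We extend this map linearly. It sends an even set of $G/F$ to the corresponding even set of $G$. The \emph{pieces} of $e$ are $\{e\}$ and, if $e$ is not a loop, $P_u$ and $P_v$. In both cases $\hat e$ is the sum of the pieces.

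Let $z$ be a set of pairs of edges. Edge sets $P,Q$ \emph{conflict} if there is $\{a,b\}\in z$ with $a\in P$ and $b\in Q$, where $a,b$ do not both lie in $P\cap Q$. Let $z/F$ consist of the pairs $\{e,f\}$ of distinct edges outside $F$ for which a piece of $e$ conflicts with a piece of $f$.

\begin{lemma}\label{lem:forms}
Let $\beta$ represent $\rho$, with $\supp\beta\subseteq z$.
\begin{enumerate}
\item[(a)] If $\beta$ is alternating, then $(x,y)\mapsto\beta(\hat x,\hat y)$ is an alternating form that represents $\rho/F$ and has support in $z/F$. In particular, if $z$ is admissible, so is $z/F$.
\item[(b)] For any $\beta$, we can efficiently find a rotation system $\rho'$ obtained from $\rho$ by flips, and a form representing $\rho'/F$ with support in $z/F$. This does not require knowing $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Observation~\ref{obs:form}(b), the form $\beta(\hat x,\hat y)$ represents $\rho/F$. If pieces $P,Q$ of distinct edges do not conflict, then $\beta(P,Q)=\beta(P\cap Q,P\cap Q)$, and $P\cap Q$ is empty or is a root path $P_v$. So the support lies in $z/F$, provided that $\beta(P_v,P_v)=0$ for all $v$. This holds if $\beta$ is alternating.

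In general, flip the set $S=\{v:\beta(P_v,P_v)=1\}$. The new system is represented by $\beta'(x,y)=\beta(x,y)+\sum_{e\in\out(S)}x_ey_e$, which has the same support as $\beta$. No root lies in $S$, so $|P_v\cap\out(S)|$ is odd iff $v\in S$. Thus $\beta'(P_v,P_v)=0$ for all $v$.
\end{proof}

\begin{theorem}\label{thm:contract}
We can efficiently sample $F$ so that the following hold.
\begin{enumerate}
\item[(a)] For every edge $a$, $\ \Ex\sum_{e\notin F:\,a\in\hat e}w(e)\le O(c\log m)\,\bar w(a)$.
\item[(b)] For every admissible $z$, $\ \Ex\sum_{\{e,f\}\in z/F}w(e)w(f)\le O(c^2\log^2m)\sum_{\{a,b\}\in z}\bar w(a)\bar w(b)$.
\end{enumerate}
\end{theorem}

Let $z[X]$ denote the pairs of $z$ that consist of two non-loop edges of $E(X)$. We need the following lemma, which is proved in Appendix~\ref{app:flow}.

\begin{lemma}\label{lem:flow}
Let $d$ be $c$-routable on $X$, with total weight $0<k\le m^{O(1)}$. We can efficiently sample a center, and a flow $\phi$ in $G[X]$ in which each $v$ sends $d(v)$ units to the center, so that one of the following holds.
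\begin{enumerate}
\item[(i)] $\Ex\,\phi(a)^2=O(c^2\log^2m)$ for every edge $a$.
\item[(ii)] $\Ex\,\phi(a)\le c$ for every edge $a$, and $k^2\le240c^2|z[X]|$ for every admissible $z$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:contract}]
We treat the sets $X$ independently. If $d$ vanishes on $X$, take any tree. Otherwise, sample $\phi$ from Lemma~\ref{lem:flow}, and cancel its directed cycles. The center becomes the root. Every vertex with positive outflow independently picks an outgoing edge, with probability proportional to its flow, as the edge to its parent. The remaining non-root vertices have $d(v)=0$, and we attach them arbitrarily.

Let $p_v(a)$ be the probability that $a\in P_v$, given $\phi$. By induction along a topological order of the flow, $\sum_vd(v)p_v(a)=\phi(a)$. In both cases of the lemma $\Ex\,\phi(a)=O(c\log m)$, and (a) follows.

For (b), we add up the weights of all conflicting pairs of pieces. The piece $\{e\}$ has weight $w(e)$, and the piece $P_v$ has total weight at most $d(v)$. Conflicts between two single edges, between a single edge and a path, and between paths in different sets $X$ are within the claimed bound, by the previous paragraph and independence. It remains to show that, for each $X$,
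\begin{equation}\label{eq:same}
\Ex\sum_{u,v\in X}d(u)d(v)\cdot\mathbf 1[P_u\text{ and }P_v\text{ conflict}]\le O(c^2\log^2m)\,|z[X]| .
\end{equation}
In case (ii) this is clear, as the sum is at most $k^2$.

In case (i), fix $\phi$ and two vertices $u,v$ of positive weight. Reveal $P_v$. Let $P'_u$ be the path from $u$ that uses fresh random choices at the vertices of $P_v$, and the actual choices elsewhere. Then $P'_u$ is independent of $P_v$, has the distribution of $P_u$, and contains $P_u\setminus P_v$. Hence
\[
\Pr[a\in P_u\setminus P_v\text{ and }b\in P_v]\le p_u(a)p_v(b).
\]
The same holds with $u$ and $v$ exchanged. So, given $\phi$, the sum in~\eqref{eq:same} has expectation at most $4\sum_{\{a,b\}\in z[X]}\phi(a)\phi(b)$. Now use (i) and the Cauchy--Schwarz inequality.
\end{proof}

\section{The Algorithm}\label{sec:alg}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:summary}
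Given a loopless graph $G$, we can efficiently sample a function $\Phi$ on its rotation systems, such that for every rotation system $\rho$:
\begin{enumerate}
\item[(a)] a drawing that respects $\rho$ and has $\Phi(\rho)$ crossings can be found efficiently;
\item[(b)] $\Ex\,\Phi(\rho)\le O(\log^{16}m)\norm\rho$;
\item[(c)] we can efficiently list equations of the form $s_u+s_v=0$ or $s_u+s_v=1$, such that every $s\in\F^V$ violates exactly $\Phi(\rho^s)$ of them. Here $\rho^s$ is obtained from $\rho$ by flipping the vertices with $s_v=1$, and we allow $u=v$.
\end{enumerate}
\end{theorem}

We first derive Theorem~\ref{thm:rot} and Corollary~\ref{cor:odd}. In both, Theorem~\ref{thm:summary} is applied to each connected component, after subdividing the loops. By Observation~\ref{obs:form}(b), subdividing does not increase $\norm\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
Orient the given cyclic orders arbitrarily, obtaining $\rho$. An optimal drawing, with $\opt$ crossings, respects some $\rho^{s}$. By Lemma~\ref{lem:drawing} and (b), $\Ex\,\Phi(\rho^s)\le O(\log^{16}m)\opt$. By (c) and Theorem~\ref{thm:uncut}, we can minimize $\Phi$ over all flips within a factor $O(\sqrt{\log m})$. Part (a) gives the drawing.
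\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
By Lemma~\ref{lem:drawing}, it is enough to prove the following for a constant $C$ and for possibly disconnected graphs. If an alternating form $\beta$ with $|\supp\beta|\le k$ represents $\rho$, then some drawing that respects $\rho$ has at most $C|\supp\beta|\log^{16}k$ crossings. We use induction on the number of edges, with the reductions of~\cite{PSS07}. If every edge belongs to a pair of $\supp\beta$, there are at most $2k$ edges, and Theorem~\ref{thm:summary} applies.

Otherwise, let $e$ belong to no pair. If $e$ is not a loop, contract it. The restriction of $\beta$ represents $\rho/e$, and the contraction can be undone in any drawing without new crossings.

If $e$ is a loop at $v$, its half-edges divide the order at $v$ into two intervals. Delete $e$, and split $v$ into $v'$ and $v''$, one for each interval. A path $y$ from $v'$ to $v''$ would be an even set of the original graph with $\omega(e,y)=1$, whereas $\beta(e,y)=0$. So $v'$ and $v''$ lie in different components. On even sets of the new graph, $\omega_v=\omega_{v'}+\omega_{v''}$, so each component is represented by the restriction of $\beta$ to it. Draw the components separately by induction, with the gaps left at $v'$ and $v''$ on the outer face. Identify $v'$ with $v''$, and draw $e$ around the component of $v'$.
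\end{proof}

We now prove Theorem~\ref{thm:summary}, assuming Theorem~\ref{thm:partition}. Let $\mathcal W$ be the family from Section~\ref{sec:overview}.

\subsection{Step 1: Rotation Systems for the Torsos}

For each cell $C$, independently sample a rooted spanning tree $T_C$ of $G[C]$. We use Theorem~\ref{thm:contract} with $c=c_1$, weight $1$ on $\out(C)$, and weight $0$ elsewhere. Let $O_C$ be the cyclic order of $\out(C)$ in $\rho/T_C$. We define a rotation system $\rho_W$ of $H_W$ as follows. A child that is a single vertex keeps its order, and a child cell $C$ gets $O_C$. The root gets the reverse of $O_W$, except that the root $v_0$ of $H_{W_0}$ keeps its order.

\begin{lemma}\label{lem:torso}
$\Ex\sum_{W\in\mathcal W}\norm{\rho_W}\le O(\log^8m)\norm\rho$.
\end{lemma}
\begin{proof}
Let $\beta$ be an alternating form representing $\rho$, with support $z$ of size $\norm\rho$. Let $z_W$ consist of the pairs of $z$ in which at least one edge has an endpoint in $W$. Since $\sum_W|z_W|=O(\log m)|z|$, it suffices to show that $\Ex\norm{\rho_W}=O(\log^7m)|z_W|$.

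For an edge $e$ of $H_W$, let $\hat e$ be its lift with respect to the trees of the child cells of $W$. These trees form a forest as in Theorem~\ref{thm:contract}, for the weights that are $1$ on $E(H_W)$ and $0$ elsewhere. By that theorem and Lemma~\ref{lem:forms}(a), the form $\beta(\hat x,\hat y)$ on $\F^{E(H_W)}$ has support of expected size $O(\log^6m)|z_W|$. If $W=W_0$, this form represents $\rho_W$, and we are done.

Suppose now that $W$ is a cell. For $e\in\out(W)$, let $\check e$ be the lift of $e$ with respect to $T_W$. Independently of the trees, sample a center and a flow witnessing that $V\setminus W$ is $c_2$-linked. Let $Q_e$ be a random flow path from the outer endpoint of $e$ to this center. For the other edges of $H_W$, put $\check e=Q_e=0$. Extend both maps linearly.

Let $x,y$ be even sets of $H_W$. Then $\hat x+Q_x$ and $\check x+Q_x$ are even sets of $G$ that differ only on $E(W)$, and likewise for $y$. We evaluate the form of $\rho_W$ on $x,y$ using Observation~\ref{obs:form}. The children and the edges between them contribute $\omega_W(\hat x,\hat y)$. The root contributes $\omega_W(\check x,\check y)+\sum_{e\in\out(W)}x_ey_e$, and the last sum is cancelled by the terms of the edges at the root. So the value is
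\begin{align*}
\omega_W(\hat x,\hat y)+\omega_W(\check x,\check y)
&=\omega(\hat x+Q_x,\hat y+Q_y)+\omega(\check x+Q_x,\check y+Q_y)\\
&=\beta(\hat x,\hat y)+\beta(\check x,\check y)+\beta(\hat x+\check x,Q_y)+\beta(Q_x,\hat y+\check y).
\end{align*}
The first equality holds because all terms outside $\omega_W$ appear twice. In the second, the two copies of $\beta(Q_x,Q_y)$ cancel. The last expression is therefore an alternating form that represents $\rho_W$.

Its first two terms have supports of expected size $O(\log^6m)|z_W|$, by Theorem~\ref{thm:contract}(b). If $\beta(\hat e+\check e,Q_f)=1$, then some $\{a,b\}\in z_W$ has $a\in\hat e+\check e\subseteq E(W)$ and $b\in Q_f$. For fixed $a,b$, the expected number of such edges $e$ is $O(\log^3m)$, by Theorem~\ref{thm:contract}(a). The expected number of such edges $f$ is at most $c_2=O(\log^4m)$. The two numbers are independent, and the bound follows.
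\end{proof}

\subsection{Step 2: Drawing the Torsos}

\begin{lemma}\label{lem:chain}
Given a chain $H$ with its sets $A_t,L_t$, we can efficiently sample a spanning tree $T$, such that $\Ex\,I(T,\sigma)\le O(\log^8m)\norm\sigma$ for every rotation system $\sigma$ of $H$.
\end{lemma}
\begin{proof}
We contract three forests in turn. First, apply Theorem~\ref{thm:contract} to $A_0,\ldots,A_r$, with unit weights. By Lemma~\ref{lem:forms}(a), this multiplies $\norm\sigma$ by $O(\log^6m)$ in expectation. Each $A_t$ is now a single vertex.

Second, for each $t<r$, independently choose a uniformly random edge $a_t\in E(A_t,A_{t+1})$, and contract these edges. By (C1), $a_t$ is the only chosen edge in $\out(L_t)$. For an edge $e$ that is not chosen, let $\tilde e=e+\sum_{t:\,e\in\out(L_t)}a_t$. An even set meets every cut in an even number of edges, so $x\mapsto\tilde x$ sends each even set of the contracted graph to the corresponding even set before the contraction. Thus, if $\beta$ is an alternating representation before the contraction, $\beta(\tilde x,\tilde y)$ is one after it. Its support has size at most $\sum_{\{a,b\}\in\supp\beta}\lambda(a)\lambda(b)$, where $\lambda(a_t)=|\out(L_t)|$, and $\lambda=1$ on the other edges. Two edges of the same set $E(A_t,A_{t+1})$ are never both chosen, and different sets are independent. So (C2) gives $\Ex[\lambda(a)\lambda(b)]\le161^2$.

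Now all sets $A_t$ form a single vertex. By (C3) and the max-flow min-cut theorem, all other vertices $v$ can send $\deg(v)$ units each to it, with congestion $500$. Third, apply Theorem~\ref{thm:contract} to the whole vertex set, with unit weights and $c=500$. This costs a factor $O(\log^2m)$.

The three forests form a spanning tree $T$. In the one-vertex graph $H/T$ every edge is an even set, so $\norm{\sigma/T}=I(T,\sigma)$.
\end{proof}

\subsection{Step 3: Combining the Drawings}

For each $W\in\mathcal W$, sample a spanning tree $T^*_W$ of $H_W$ from Lemma~\ref{lem:chain}, independently of Step 1. Define
\[
\Phi(\rho)=\sum_{W\in\mathcal W}I(T^*_W,\rho_W).
\]
Part (b) of Theorem~\ref{thm:summary} follows from Lemmas~\ref{lem:torso} and~\ref{lem:chain}.

For (a), take the tree drawing of each torso on its own sphere. If a cell $C$ is a child of $W$, remove a small disc around the vertex $C$ of $H_W$, and one around the root of $H_C$. The edges of $\out(C)$ meet the two boundary circles in opposite orders, so we can glue the circles with these edges matched. The result is a drawing of $G$ on a sphere that respects $\rho$ and has no new crossings.

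For (c), expand each contracted vertex of $T^*_W$ into a copy of its tree $T_C$, using the mirror image of $T_W$ for the root when $W\ne W_0$. This gives a tree whose vertices are copies of vertices of $G$. Let $e,f$ be edges of $H_W$ outside $T^*_W$, and consider the subtree spanned by their four half-edges, viewed as leaves. Either it has a vertex of degree $4$, or it has two vertices of degree $3$, which are copies of some $u$ and $v$. In the first case, flips do not affect whether $e,f$ interlace. In the second case, this is changed by a flip of either branching vertex, and by no other flip. So interlacing is the violation of one equation of the required form. This completes the proof of Theorem~\ref{thm:summary}.

\section{Iteration Execution}\label{sec:iter}

In this section we prove Theorem~\ref{thm:partition}. We start with the partition of $W$ into single vertices, and improve it iteratively. Let $H$ be the current torso, and let $u_0$ be its root. Give the edges at $u_0$ \emph{capacity} $1$, and all other edges capacity $20$. A set $S\subseteq V(H)\setminus\{u_0\}$ is \emph{reducible} if the following hold.
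\begin{enumerate}
\item[(R1)] The children in $S$ contain at most $|W|/2$ vertices of $G$ in total.
\item[(R2)] $|E_H(S)|>|\out(S)|$.
\item[(R3)] The set of vertices of $G$ that lie in no child in $S$ is $c_2$-linked.
\end{enumerate}

Given a reducible set $S$, apply Theorem~\ref{thm:wl} to the union of its children, and replace these children by the resulting sets. Each new child is a single vertex or a cell of size at most $|W|/2$. The $|E_H(S)|+|\out(S)|$ edges of $H$ that touch $S$ are replaced by at most $2|\out(S)|$ edges. So $|E(H)|$ decreases, and there are at most $m$ iterations. It is therefore enough to show how to either find a reducible set, or show that $H$ is a chain.

\subsection{Step 1: Finding Hubs}

We build a family of disjoint $500c_1$-tight sets $X\subseteq V(H)\setminus\{u_0\}$, each with
\begin{equation}\label{eq:dense}
|E_H(X)|>60|\out(X)| .
\end{equation}
Suppose some set $Y$, disjoint from $u_0$ and from the sets found so far, has $\vol(Y)>500|\out(Y)|$. Such a set can be found by a minimum cut computation. Apply Corollary~\ref{cor:wl} to $Y$ in $H$, with $\mu=500$. The parts are $500c_1$-tight and $c_1$-linked, and $\sum_X|\out(X)|<\vol(Y)/125$. So some part has $\vol(X)>125|\out(X)|$, which implies~\eqref{eq:dense}. We add this part to the family and continue.

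When the process stops, contract each set of the family, and call the resulting graph $\bar H$. The contracted vertices and $u_0$ are the \emph{hubs}. We now have
\begin{equation}\label{eq:rest}
\vol(Y)\le500|\out(Y)|\quad\text{for every $Y\subseteq V(\bar H)$ that contains no hub.}
\end{equation}
We identify vertex sets of $\bar H$ with the corresponding sets of $H$. For disjoint sets $P,Q$, we write $[P,Q]$ for the total capacity of the edges between them, and $[P]$ for the total capacity of $\out(P)$.

\begin{claim}\label{claim:reduce}
Let $S\subseteq V(\bar H)\setminus\{u_0\}$ satisfy (R1), and contain a hub $u$ with $[S]\le2[u]$. Suppose that the edges of $\out(S)$ can send one unit each to a common vertex outside $S$, by a flow that stays outside $S$ and obeys the capacities. Then $S$ is reducible.
\end{claim}
\begin{proof}
If $u$ comes from $X$, then $|\out(S)|\le[S]\le40|\out(X)|$, so~\eqref{eq:dense} gives (R2). For (R3), we extend the flow by Observation~\ref{obs:lift}. Expanding the hubs outside $S$, other than $u_0$, gives expected load at most $20c_1$. Expanding the child cells outside $S$ then gives at most $20c_1^2=c_2$. Each edge at $u_0$ carries at most one unit, so expanding $u_0$ into $V\setminus W$ gives expected load at most $c_2$ there as well.
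\end{proof}

This last step is the reason for the small capacities at the root: they keep $c_2$ from growing with the depth of the recursion.

\subsection{Step 2: Ordering the Hubs}

Compute a Gomory--Hu tree for the hubs in $\bar H$, with the above capacities~\cite{GH}. This is a tree on the hubs, together with a partition of $V(\bar H)$ into parts that contain one hub each. For every tree edge $uv$, the parts on its two sides form a minimum $u$--$v$ cut. By the max-flow min-cut theorem, the edges of this cut can simultaneously send their full capacities to $u$ within the side of $u$, and similarly for $v$.

By Claim~\ref{claim:reduce}, the part of a leaf other than $u_0$ is reducible whenever it satisfies (R1). At most one part violates (R1). So we may assume that the tree is a path $u_0,u_1,\ldots,u_r$, with parts $V_0,\ldots,V_r$, and that $V_1,\ldots,V_{r-1}$ satisfy (R1). For $t<r$, let $L_t=V_0\cup\cdots\cup V_t$ and $k_t=[L_t]$.

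For each $t$, use a minimum cut computation to find a set $Y_t\subseteq V_t\setminus\{u_t\}$ that maximizes
\[
[Y_t,\,V(\bar H)\setminus V_t]-5\,[Y_t,\,V_t\setminus Y_t],
\]
and let $A_t=V_t\setminus Y_t$. Property (C1) is clear, and (C3) follows from~\eqref{eq:rest}.

Fix $t$, and write $A=A_t$, $Y=Y_t$, $L=\bigcup_{s<t}V_s$ and $Q=\bigcup_{s>t}V_s$. Comparing $Y$ with $Y\cup Z$ and with $Y\setminus Z$ gives
\begin{align}
[Z,L\cup Q]+5[Z,Y]&\le5[Z,A\setminus Z]&&\text{for all }Z\subseteq A\setminus\{u_t\},\label{eq:inA}\\
5[Z,A]&\le[Z,L\cup Q]+5[Z,Y\setminus Z]&&\text{for all }Z\subseteq Y.\label{eq:inY}
\end{align}
By~\eqref{eq:rest} and~\eqref{eq:inA}, every $Z\subseteq A\setminus\{u_t\}$ has $\vol(Z)=O(|E(Z,A\setminus Z)|)$. So the vertices $v\in A\setminus\{u_t\}$ can send $\deg(v)$ units each to $u_t$, inside $A$, with constant congestion. The hub $u_t$ is either $u_0$ or an $O(c_1)$-tight set. Routing on to the center of that set shows that $A$ is $O(c_1)$-tight in $H$.

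\subsection{Step 3: Connecting Consecutive Sets}

It remains to establish (C2), or to find a reducible set. We keep the notation $A,Y,L,Q$. Moving $Y$ across either of the two minimum cuts next to $V_t$ cannot make it smaller, so
\[
[L,Y]\le[A,Y]+[Y,Q],\qquad[Y,Q]\le[A,Y]+[L,Y].
\]
The first inequality is trivial when $t=0$, and the second when $t=r$. Taking $Z=Y$ in~\eqref{eq:inY} gives $5[A,Y]\le[L,Y]+[Y,Q]$. Together, these imply
\begin{equation}\label{eq:Y}
[A,Y]\le\tfrac12[Y,Q],\qquad[L,Y]\le\tfrac32[Y,Q],\qquad[Y,Q]\le\tfrac32[L,Y].
\end{equation}

\begin{claim}\label{claim:left}
If $t\ge1$, then $[L,A]\ge k_{t-1}/4$.
\end{claim}
\begin{proof}
If $t<r$, then $A$ separates $u_t$ from $u_{t+1}$, so $k_t\le[A]$. This says that $[Y,Q]+[L,Q]\le[L,A]+[A,Y]$, which also holds when $t=r$. By~\eqref{eq:Y}, $\frac12[Y,Q]+[L,Q]\le[L,A]$. Hence
\[
k_{t-1}=[L,A]+[L,Y]+[L,Q]\le[L,A]+\tfrac32[Y,Q]+[L,Q]\le4[L,A].\qedhere
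\]
\end{proof}

\begin{claim}\label{claim:right}
If $t<r$, then either $[L\cup Y,Q]\le k_t/8$, or $A$ is reducible.
\end{claim}
\begin{proof}
If $t=0$, then $L=\emptyset$, and $[Y,Q]=0$ by~\eqref{eq:Y}. So assume that $t\ge1$ and $[L\cup Y,Q]>k_t/8$. We check the conditions of Claim~\ref{claim:reduce}. The set $A\subseteq V_t$ satisfies (R1). By~\eqref{eq:Y},
\[
[A]\le[L,A]+[A,Q]+[Y,Q]\le k_{t-1}+k_t\le2[u_t].
\]
We now send one unit from each edge of $\out(A)$ to $u_{t-1}$, in four stages. The edges from $A$ to $Y\cup Q$ all have capacity $20$.
\begin{enumerate}
\item By~\eqref{eq:inY}, the edges of $E(A,Y)$ can send their full capacities through $Y$ to $L\cup Q$. So they can send one unit each, using at most a $1/20$ fraction of every capacity.
\item The flow that enters $Q$, either directly from $A$ or through $Y$, uses at most a $1/20$ fraction of the capacity of each edge of $\out(Q)$. We forward it inside $Q$ to $u_{t+1}$, again using at most this fraction of every capacity. Its total value is at most $k_t/20$.
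\item Take a flow of value $k_t$ from $u_{t+1}$ to $u_t$, and cut each of its paths at its first vertex in $L\cup A$. The paths that end in $L$ avoid $A$. Their total value is at least
\[
k_t-[A,Q]-[A,Y]=[L\cup Y,Q]-[A,Y]\ge\tfrac12[L\cup Y,Q]>k_t/16 .
\]
We use them to move the flow from $u_{t+1}$ to $L$. This takes at most a $4/5$ fraction of every capacity.
\item All the flow, including that of the edges of $E(A,L)$, has now reached $L$. No capacity is exceeded, and no edge inside $L$ has been used. We forward the flow inside $L$ to $u_{t-1}$.\qedhere
\end{enumerate}
\end{proof}

Suppose that no reducible set has been found, and consider the cut $\out(L_t)$. By Claim~\ref{claim:left}, its edges with an endpoint in $A_{t+1}$ have capacity at least $k_t/4$. By Claim~\ref{claim:right}, its edges with no endpoint in $A_t$ have capacity at most $k_t/8$. So $[A_t,A_{t+1}]\ge k_t/8$, and $|E(A_t,A_{t+1})|\ge k_t/160\ge|\out(L_t)|/160$. This is (C2), and Theorem~\ref{thm:partition} follows.

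\section{Graphs of Arbitrary Degree}\label{sec:general}

In this section no rotation system is given, and we have to find one. We prove the following theorem.

\begin{theorem}\label{thm:additive}
Given a loopless multigraph $G$ with $n$ vertices and $m$ edges, an efficient randomized algorithm finds a drawing whose expected number of crossings is at most $2^{O(\sqrt{\log m\log\log m})}(\optcro G+nm)$.
\end{theorem}

Theorem~\ref{thm:all} follows by scaling. We treat each connected component separately, and draw the planar ones without crossings. So let $G$ be connected and non-planar. Replace each edge by $N=nm$ parallel copies. The new graph has $Nm$ edges and crossing number at most $N^2\optcro G$. Theorem~\ref{thm:additive} draws it with $2^{O(\sqrt{\log n\log\log n})}N^2(\optcro G+1)$ crossings in expectation. Keep one random copy of each edge. Each crossing survives with probability at most $1/N^2$, and $\optcro G\ge1$.

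The proof of Theorem~\ref{thm:additive} has four steps.

\subsection{Step 1: A Single Spanning Tree}

\begin{theorem}\label{thm:tree}
For some $\alpha=2^{O(\sqrt{\log m\log\log m})}$, we can efficiently sample a spanning tree $T$ of any graph $G$ with at most $m$ edges, so that the following hold.
\begin{enumerate}
\item[(a)] Every edge lies on at most $\alpha$ fundamental cycles in expectation.
\item[(b)] For every rotation system $\rho$ and every form $\beta$ that represents it, we can efficiently find, from $\beta$ and the sample, a system $\rho'$ obtained from $\rho$ by flips, with $\Ex\,I(T,\rho')\le\alpha(|\supp\beta|+\optcro G)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mu=4\lceil2^{\sqrt{\log m\log\log m}}\rceil$ and $G_0=G$. Let $w_t$ be $1$ on the non-loop edges of $G_t$, and $1/\mu$ on its loops. While $G_t$ has more than one vertex, partition its vertex set by Corollary~\ref{cor:wl}. Apply Theorem~\ref{thm:contract} to the parts, with $c=c_1$, weight $1$ on edges between parts, and weight $1/\mu$ on all other edges. Let $F_t$ be the resulting forest, and let $G_{t+1}=G_t/F_t$. In this application, $\bar w=w_t$, and $w=w_{t+1}$ outside $F_t$. Each round divides the number of non-loop edges by at least $\mu/2$. So we reach a single vertex after $\ell=O(1+\log m/\log\mu)$ rounds. Let $T=\bigcup_tF_t$ and $\alpha=\mu^2(\log m)^{O(\ell)}$.

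For (a), fix an edge $a$. Let $N_t$ be the set of edges of $G_t$ whose iterated lift to $G$ contains $a$. The lift of any edge of $N_{t+1}$ contains an edge of $N_t$. So Theorem~\ref{thm:contract}(a) gives $\Ex\,w_{t+1}(N_{t+1})\le O(\log^3m)\,\Ex\,w_t(N_t)$. The iterated lifts of the edges of $G_\ell$ are the fundamental cycles, and $|N_\ell|=\mu\,w_\ell(N_\ell)$.

For (b), let $z_0$ consist of $\supp\beta$ and of the pairs that cross in an optimal drawing of $G$. This set is admissible by Lemma~\ref{lem:drawing}, and hence so are the sets $z_{t+1}=z_t/F_t$. By Theorem~\ref{thm:contract}(b), each round multiplies $\Ex\sum_{\{a,b\}\in z_t}w_t(a)w_t(b)$ by $O(\log^6m)$. Therefore $\Ex|z_\ell|\le\alpha|z_0|$. Apply Lemma~\ref{lem:forms}(b) in every round. To flip a vertex of $G_t$, we flip all vertices of $G$ that it contains. In the end we have a system $\rho'$, and a representation of $\rho'/T$ with support in $z_\ell$. Since $G_\ell$ has one vertex, all interlacing pairs lie in this support.
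\end{proof}

Sample such a tree $T$ for the input graph, and let $K=\min_\rho I(T,\rho)$. Part (b), applied to an optimal drawing, gives $\Ex K\le2\alpha\optcro G$. From now on $T$ is fixed, and we look for a rotation system with few interlacing pairs.

\subsection{Step 2: A Relaxation}

Call the edges outside $T$ \emph{chords}. Thicken $T$, so that each vertex becomes a disc and each edge becomes a band. A chord $g$ can be drawn inside the thickened tree, along the path $\gamma_g\cap T$, and two interlacing chords must then cross.

For each vertex $u$ we define a multigraph $H_u$, which need not be connected. Its vertices, called \emph{ports}, are the half-edges at $u$. Each chord $g$ whose cycle $\gamma_g$ visits $u$ gives an edge of $H_u$, also denoted by $g$, joining the two ports that $\gamma_g$ uses. If ports $i,i'$ are the two halves of an edge of $T$, then the same chords are incident to $i$ and to $i'$.

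For every three distinct ports of $H_u$, we introduce a variable $o(i,j,k)\in\F$, intended to be $1$ iff $i,j,k$ appear clockwise. Exchanging two arguments complements its value, so there is one free variable per triple. At each port $i$ we define a tournament $t_i$ on the incident edges, that is, a function with $t_i(g,f)+t_i(f,g)=1$ for $g\ne f$. The value $t_i(g,f)=1$ is intended to say that $g$ precedes $f$ counterclockwise along the port.
\begin{itemize}
\item If $g=ij$ and $f=ik$ with $j\ne k$, then $t_i(g,f)=o(i,j,k)$.
\item If $g$ and $f$ both join $i$ to $j$, then $t_i(g,f)$ is a new variable, and $t_j(g,f)=1+t_i(g,f)$.
\end{itemize}
These are exactly the conditions under which two adjacent edges do not cross in the disc of $u$. We impose the following equations.
\begin{enumerate}
\item[(A)] For each ordered pair $(g,f)$ of edges $g=ij$ and $f=kl$ of $H_u$ with four distinct ends: $o(i,j,k)=o(i,j,l)$.
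\item[(B)] For each edge of $T$ with ports $i,i'$, and each pair $\{g,f\}$ of chords incident to them: $t_i(g,f)\ne t_{i'}(g,f)$.
\end{enumerate}

\begin{claim}\label{claim:relax}
Some assignment violates at most $2K$ equations. Moreover, $\sum_u\optcro{H_u}\le K$.
\end{claim}
\begin{proof}
Take $\rho$ with $I(T,\rho)=K$, and give the variables $o$ their intended values. Consider two chords whose cycles meet. If the cycles meet in a single vertex $u$, the pair has two equations of type (A), and they are violated iff the chords interlace. These interlacing pairs are also the crossings of a straight-line drawing of $H_u$ with its ports on a circle. This proves the second statement.

Otherwise the cycles share a path of $T$. The pair has one equation of type (B) for each edge of this path, and one private variable at each inner vertex. So we can satisfy all these equations except possibly the last. The last one is then violated iff the two curves cross, exactly once, in the thickened tree. This happens iff the chords interlace.
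\end{proof}

Using Theorem~\ref{thm:uncut}, we find an assignment that violates $R\le O(\sqrt{\log m})K$ equations.

\subsection{Step 3: Ordering the Edges at Each Port}

The tournaments need not be transitive. Choose one uniformly random ranking of all chords, and run \emph{quicksort} at every port, as follows. The lowest-ranked element $p$ of the current set is its \emph{pivot}. An element $f$ is placed after $p$ if $t_i(p,f)=1$, and before $p$ otherwise. Both sides are then sorted recursively. Let $<_i$ be the resulting order. The \emph{search path} of $g$ consists of the pivots of all sets that contain $g$, including $g$ itself. The next lemma is proved in Appendix~\ref{app:sort}.

\begin{lemma}\label{lem:sort}
Consider quicksort on a tournament with at most $m$ elements.
\begin{enumerate}
\item[(a)] Every element lies on $O(\log m)$ search paths in expectation.
\item[(b)] If two tournaments differ on $D$ pairs and are sorted with the same ranking, then the two orders differ on $O(D\log^2m)$ pairs in expectation.
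\item[(c)] Suppose the elements are divided into classes, and all arcs between any two classes have the same direction. Then each class is consecutive in the output, and is ordered as if it were sorted alone. The classes are ordered as if their lowest-ranked elements were sorted alone. In that run, the search path of a class is contained in the actual search path of each of its elements.
\end{enumerate}
\end{lemma}

Part (c) applies to the classes of parallel edges at a port. In particular, the edges joining $i$ to $j$ appear in opposite orders in $<_i$ and $<_j$.

Fix $u$ and an edge $g=ij$ of $H_u$. Let $Z_g$ be the set of edges $f$ of $H_u$ for which $(p,f)$ violates (A) for some $p$ on the search path of $g$ at $i$ or at $j$. By Lemma~\ref{lem:sort}(a),
\begin{equation}\label{eq:Z}
\Ex\sum_u\sum_{g\in E(H_u)}|Z_g|=O(R\log m).
\end{equation}
Quicksort may reverse many pairs of a tournament. The next lemma shows that, outside $Z_g$, these reversals cancel along every cycle.

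\begin{lemma}\label{lem:side}
We can efficiently find a set $b_g\subseteq Z_g$, such that every even set $y$ of $H_u$ satisfies
\[
y_g+\sum_{f>_ig}y_f+\sum_{f>_jg}y_f=\sum_{f\in b_g}y_f .
\]
\end{lemma}
\begin{proof}
For a function $\sigma$ from the ports to $\F$, put $\partial\sigma(kl)=\sigma(k)+\sigma(l)$. The vector $\partial\sigma$ is orthogonal to all even sets. So it suffices to show that the coefficient vector of the left side agrees, outside $Z_g$, with a sum of such vectors.

First use the tournaments $t_i,t_j$ in place of the orders $<_i,<_j$. Let $\sigma(i)=0$, $\sigma(j)=1$, and $\sigma(k)=o(i,j,k)$ for all other $k$. By the definition of the tournaments, the coefficient of every edge $f$ incident to $i$ or $j$ is $\partial\sigma(f)$. Any other edge $f$ has coefficient $0$, and $\partial\sigma(f)=0$ unless $(g,f)$ violates (A).

Now pass to the orders. The changes at $i$ and at $j$ cancel on edges parallel to $g$. We treat the remaining changes at $i$; those at $j$ are symmetric. By Lemma~\ref{lem:sort}(c), we can view quicksort at $i$ as sorting the neighbors of $i$. Let $j_1,\ldots,j_s=j$ be the search path of $j$. Then
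\begin{equation}\label{eq:path}
o(i,j_h,j_q)=o(i,j_h,j)\qquad\text{for }h<q\le s.
\end{equation}
Put $\tau(i)=\tau(j_1)=\cdots=\tau(j_s)=0$. For any other port $k$, let $h(k)$ be the first $h<s$ with $o(i,j_h,k)\ne o(i,j_h,j)$, and let $h(k)=s$ if there is none. Put
\[
\tau(k)=o(i,j_{h(k)},k)+o(i,j,k).
\]
If $k$ is a neighbor of $i$, the first term is $1$ iff $k$ is placed after $j$. Each pivot $j_h$ is placed relative to $j$ as the tournament prescribes. So $\partial\tau$ describes the changes on the edges at $i$, and it is $0$ on the edges joining $i$ to $j$.

It remains to show that $\tau(k)=\tau(l)$ for every edge $kl\notin Z_g$ that is not incident to $i$. For such an edge, $o(i,j_h,k)=o(i,j_h,l)$ whenever $j_h\notin\{k,l\}$. This settles the case where neither end is on the search path. If both are, both values are $0$. So let $l=j_q$, let $k$ be off the path, and write $h=h(k)$. If $h=s$, then $\tau(k)=0$. Otherwise,~\eqref{eq:path} implies that $q\le h<s$, and so $o(i,j,k)=o(i,j,j_q)$. If $h=q$, then
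\[
o(i,j_h,k)=1+o(i,j_q,j)=o(i,j,j_q).
\]
If $h>q$, then by~\eqref{eq:path},
\[
o(i,j_h,k)=o(i,j_h,j_q)=1+o(i,j_q,j_h)=1+o(i,j_q,j)=o(i,j,j_q).
\]
In both cases $\tau(k)=0=\tau(l)$.
\end{proof}

\subsection{Step 4: Ordering the Ports}

A \emph{layout} of $H_u$ is a cyclic order of its half-edges in which, for every port $i$, the half-edges at $i$ are consecutive, and appear in the order $<_i$ or in its reverse. Its \emph{cost} is the number of pairs of edges whose half-edges alternate.

\begin{lemma}\label{lem:layout}
Given the orders $<_i$, we can efficiently find a layout of $H_u$ of expected cost at most
$O(\alpha)\big(\sum_g|Z_g|+|E(H_u)|+\optcro{H_u}\big)$.
\end{lemma}
\begin{proof}
Layouts of different components can be concatenated at no cost, so we assume that $H_u$ is connected. Let $X$ be its vertex set. For each half-edge, attach to its port a new pendant edge, called its \emph{leg}. Define a rotation system in which port $i$ has its half-edges in the order $<_i$, followed by their legs in the reverse order. Let $\bar g$ consist of $g$ and its two legs.

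The pairs formed by a half-edge and its leg are nested, so $\omega_X(\bar g,\bar f)=0$ for $g\ne f$. Let $\beta$ be the form on $\F^{E(H_u)}$ with $\beta(g,f)=1$ iff $f\in b_g$. For an even set $y$ of $H_u$, the value $\omega_X(\bar g,y)$ is the left side in Lemma~\ref{lem:side}. Together with Observation~\ref{obs:form}(a), this gives
\begin{equation}\label{eq:leg}
\omega_X(\bar g,y)=\omega_X(y,\bar g)=\beta(g,y).
\end{equation}
Sum this over the edges $g$ of an even set $x$. The legs come last at every port, so they contribute nothing to $\omega_X(\bar g,y)$, and we get $\omega_X(x,y)=\beta(x,y)$. Thus $\beta$ represents the rotation system of $H_u$.

Apply Theorem~\ref{thm:tree} to $H_u$ and $\beta$. We obtain a spanning tree $T_u$ and a set of flips. Perform these flips, with the legs included, and let $\omega'_X$ be the new form. Contract $T_u$, and take the cyclic order of the legs as the layout.

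Let $\gamma'_g$ be the fundamental cycle of $g$ with respect to $T_u$, and let $\gamma'_g=0$ for $g\in T_u$. Then $\bar g+\gamma'_g$ consists of the legs of $g$ and the path of $T_u$ between them. So the legs of $g$ and $f$ alternate iff
\[
\omega'_X(\bar g,\bar f)+\omega'_X(\bar g,\gamma'_f)+\omega'_X(\gamma'_g,\bar f)+\omega'_X(\gamma'_g,\gamma'_f)=1.
\]
Flips do not affect the value on two disjoint edge sets. Hence the first term is $0$. By~\eqref{eq:leg}, the second is $0$ unless $\gamma'_f$ meets $Z_g\cup\{g\}$. By Theorem~\ref{thm:tree}(a), this happens for at most $\alpha\sum_g(|Z_g|+1)$ pairs in expectation. The third term is symmetric. The fourth is $1$ exactly on the interlacing pairs, whose number is bounded by Theorem~\ref{thm:tree}(b).
\end{proof}

We can now complete the proof of Theorem~\ref{thm:additive}. Place the layout of each $H_u$ on the boundary of the disc of $u$, with the isolated ports in arbitrary positions between the others. Going down $T$ from a root, reflect the discs as needed, so that for each edge of $T$ the orders $<_i$ and $<_{i'}$ of its two ports both run clockwise or both run counterclockwise. The positions of the ports define a rotation system $\rho$ of $G$.

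Draw the chords in the thickened tree according to the layouts. The number of crossings in a disc is the cost of its layout. Two chords cross in a band iff $<_i$ and $<_{i'}$ agree on them. By Lemma~\ref{lem:sort}(b), applied to $t_i$ and the reverse of $t_{i'}$, the bands contain $O(R\log^2m)$ crossings in expectation. Interlacing chords must cross, and $\sum_u|E(H_u)|\le nm$. So Lemma~\ref{lem:layout}, Claim~\ref{claim:relax} and~\eqref{eq:Z} give, for fixed $T$,
\[
\Ex\,I(T,\rho)\le O(R\log^2m)+O(\alpha)(R\log m+nm+K)\le O(\alpha\log^3m)(K+nm).
\]
We output the tree drawing of $\rho$. Since $\Ex K\le2\alpha\optcro G$, its expected number of crossings is $O(\alpha^2\log^3m)(\optcro G+nm)$.

\section{Conclusions}\label{sec:concl}

We have obtained a $\poly(\dmax\log n)$-approximation for \MCN, and a subpolynomial approximation that does not depend on the degrees. The exponents of the logarithms are probably far from the best possible. The main question that we leave open is whether a polylogarithmic ratio can be achieved for all graphs. The algorithm of Section~\ref{sec:general} has ratio $O(\alpha^2\log^3n)$, so it would be enough to prove Theorem~\ref{thm:tree} with $\alpha=\poly\log m$. The decomposition of Section~\ref{sec:overview} does not give this, since its trees do not combine into a single spanning tree. We also do not know whether the crossing number is within a constant factor of the odd crossing number.

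\appendix

\section{Proof of Theorem~\ref{thm:wl}}\label{app:wl}

Let $M=\max\{2,|E(G)|\}$. Define $\psi(0)=0$, and $\psi(x)=x(1+\log x/\log M)$ for $1\le x\le M$. Then $x\le\psi(x)\le2x$, and $1\le\psi(x+1)-\psi(x)\le4$ for integers $0\le x<M$. We maintain a partition of $S$, initially with a single part, and the potential $\sum_C\psi(|\out(C)|)$. We perform the following two operations for as long as possible.

\smallskip\noindent{\bf Splitting.}
Apply Theorem~\ref{thm:LR} to $G[C]$, with $d(v)=|\out(v)\cap\out(C)|$ and $\epsilon=1/(16\log M)$. Suppose it returns a cut with $s$ edges, whose sides have weights $x_1\le x_2$. Then $s<x_1/(16\log M)$, and in particular $x_1\ge1$. Replace $C$ by the two sides. We have $\psi(x_1+x_2)-\psi(x_1)-\psi(x_2)\ge x_1/\log M$, and the cut edges add at most $8s$. So the potential drops by at least $1/(2\log M)$.

\smallskip\noindent{\bf Absorbing.}
Suppose that a part $C$ and a set $Y\subseteq S\setminus C$ satisfy
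\[
|E(Y,C)|>5s+|E(Y,V(G)\setminus S)|,\qquad\text{where }s=|E(Y,S\setminus(C\cup Y))| .
\]
Such a set can be found by a minimum cut computation. Move $Y$ into $C$, and discard any empty parts. Then $|\out(C)|$ drops by at least $4s+1$, while the boundaries of the other parts grow by at most $s$ in total. So the potential drops by at least $1$.

\smallskip
The initial potential is at most $2|\out(S)|$. Hence there are polynomially many operations, and in the end $\sum_C|\out(C)|\le2|\out(S)|$. Since no part can be split, every part is $O(\log^2m)$-linked. This defines $c_1$.

Fix a final part $C$. Since no set can be absorbed, the max-flow min-cut theorem gives a flow in which each edge of $E(C,S\setminus C)$ sends one unit to $V(G)\setminus S$, with load at most $5$ inside $S\setminus C$, and at most $1$ on each edge from $S\setminus C$ to $V(G)\setminus S$. The other edges of $\out(C)$ carry their units directly into $V(G)\setminus S$. So every edge of $\out(S)$ carries at most one unit. If $V(G)\setminus S$ is $c$-linked with $c\ge5$, Observation~\ref{obs:lift} now shows that $V(G)\setminus C$ is $c$-linked.\qed

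\section{Proof of Lemma~\ref{lem:flow}}\label{app:flow}

Fix a distribution witnessing that $d$ is $c$-routable, with each flow decomposed into paths. For vertices $u,v$ of positive weight, define a random $u$--$v$ path as follows. Sample a center, and join a random flow path from $u$ to a random flow path from $v$. Then shortcut this walk to a simple path. Let $\mathcal P$ be the distribution of this path when $u$ and $v$ are drawn independently from $d/k$. It has polynomial support, and it uses each edge with probability at most $\eta=2c/k$. Let $p$ be the probability that two independent samples of $\mathcal P$ share a vertex.

\medskip\noindent{\bf Case 1: $p\le1/30$.}
We show that the witnessing distribution satisfies (ii). Draw five independent vertices from $d/k$, and then, independently, a random path between each two of them. Two paths with four distinct indices are independent samples of $\mathcal P$. So the hypothesis of Lemma~\ref{lem:K5} holds with probability at least $1-15p\ge1/2$. By the union bound, its conclusion holds with probability at most $15\cdot2|z[X]|\eta^2$. Therefore $k^2\le240c^2|z[X]|$.

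\medskip\noindent{\bf Case 2: $p>1/30$.}
We construct a flow that satisfies (i). Index the paths as $P_s$, for $s\in[0,1]$, giving each path an interval whose length is its probability. Repeatedly discard a path if the remaining paths that meet it have measure less than $1/60$. Altogether this removes a set of intersecting ordered pairs of measure at most $1/30$. So a non-empty set $B$ of indices remains. For each $s\in B$, the set $N(s)=\{t\in B:P_t\text{ meets }P_s\}$ has measure at least $1/60$. Let $\Omega=\{(s,t):s\in B,\ t\in N(s)\}$. This is a symmetric set of measure at least $1/3600$.

For each two intersecting paths, fix a common vertex $v(s,t)=v(t,s)$. Sort $N(s)$ by the position of $v(s,t)$ along $P_s$, breaking ties by $t$. For each $j\ge0$, cut this order into $2^j$ consecutive \emph{$j$-blocks} of equal measure. This measure lies between $2^{-j}/60$ and $2^{-j}$. Let $J=O(\log m)$ be the least non-negative integer with $2^J\eta\ge1$.

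We define a random walk in $G[X]$. Its initial state $(s_0,t_0)$ is uniform in $\Omega$, and it starts at $v(s_0,t_0)$. For $j=J,J-1,\ldots,0$, it makes the following \emph{move $j$}. From state $(s,t)$, choose $t'$ uniformly in the $j$-block of $N(s)$ that contains $t$. Walk along $P_s$ from $v(s,t)$ to $v(s,t')$, and pass to state $(t',s)$. Each move preserves the uniform distribution on $\Omega$.

Fix an edge $a$. Let $g_j$ be the probability that move $j$ uses $a$, conditioned on the initial state. The move can use $a$ only if $a\in P_s$, and the block of $t$ has points $v(s,\cdot)$ on both sides of $a$. For each $s$ there is at most one such block, so
\[
\Ex\,g_j\le3600\,\eta\,2^{-j}.
\]
If $j<J$, the index $s$ has just been chosen uniformly from a set of measure at least $2^{-j-1}/60$. Hence we always have
\[
g_j\le120\cdot2^j\eta .
\]
This also holds for $j=J$, by the choice of $J$. Multiplying the two bounds gives $\Ex\,g_j^2=O(\eta^2)$.

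After move $0$ the walk is in some state $(s,t)$, and $s$ has density at most $60$, conditioned on the initial state. We add two more moves. First, walk along $P_s$ to its first endpoint $u$. Second, draw a fresh vertex $v$ from $d/k$, and follow a fresh random $u$--$v$ path. Conditioned on the initial state, the distribution of $u$ is at most $60d/k$. So each of these two moves uses $a$ with conditional probability at most $60\eta$.

The center is $v(s_0,t_0)$. Conditioned on the initial state, the walk ends at a vertex with distribution $d/k$. Let $\phi$ be the flow given by the conditional distribution of the reversed walk, multiplied by $k$. By the triangle inequality,
\[
\big(\Ex\,\phi(a)^2\big)^{1/2}\le k\,(J+3)\cdot O(\eta)=O(c\log m).
\]
Finally, all blocks are unions of intervals from one partition of $[0,1]$ of polynomial size. The walk is therefore a Markov chain with polynomially many states, and $\phi$ can be computed efficiently.\qed

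\section{Proof of Lemma~\ref{lem:sort}}\label{app:sort}

\noindent{\bf Part (a).}
A tournament on $s$ elements has at most $s/4+1$ elements of out-degree at most $s/8$, and the same holds for in-degrees. So, with probability at least $1/4$, both sides of a random pivot have size at most $7s/8$; for $s<8$ this always happens. It follows that each element $p$ lies in $O(\log m)$ sets of the recursion in expectation. In each such set $S$, it is the pivot with probability $1/|S|$, and it then lies on $|S|$ search paths.

\medskip\noindent{\bf Part (b).}
We run the two recursions together. A node is a pair $(S,S')$ of sets, one from each run, and we stop when $S\cap S'=\emptyset$. Let $p$ be the lowest-ranked element of $U=S\cup S'$. Given the history along the branch that leads to the node, $p$ is uniform in $U$. If $p\notin S\cap S'$, we stop and pay $|U|^2$. Otherwise, $p$ is the pivot in both runs. We then pay $|U|$ for each $e\in S\cap S'$ that the two tournaments place on different sides of $p$. We continue with the pair of left sides and with the pair of right sides. The payments cover all pairs that are ordered differently.

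Let $P$ be the total payment of the second kind. A pair on which the tournaments differ contributes at most $2$ to $P$, in expectation, at each node that contains it in $S\cap S'$. By the proof of (a), $\Ex P=O(D\log m)$.

The expected payment of the first kind at a node is $|U|\cdot|S\triangle S'|$. For each element of $S\triangle S'$, a payment of the second kind was made at an ancestor, whose set $U$ was at least as large. From that ancestor the element follows two branches, one in each run, for $O(\log m)$ nodes in expectation. So the payments of the first kind have expected total $O(\log m)\,\Ex P$.

\medskip\noindent{\bf Part (c).}
Suppose a set consists of two parts, and all arcs between them go from the first to the second. By induction on the size of the set, quicksort then outputs the first part followed by the second. Within each part, it uses the same pivots and makes the same splits as if that part were sorted alone.

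Now let $p$ be the first pivot, and let $M$ be its class. Every other class goes entirely to one side of $p$. On the right side, all arcs go from the elements of $M$ to the other elements. On the left side, they go in the opposite direction. By the previous paragraph, $M$ ends up consecutive around $p$, and is sorted as if it were alone. The other elements of each side are sorted as if $M$ were absent. The statement follows by induction.\qed

\end{document}
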